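\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{{\sf b}}
\newcommand{\one}{\mathbf 1}
\newcommand{\no}{\varnothing}
\newcommand{\ls}{\lesssim}
\newcommand{\sm}{\setminus}
\newcommand{\ox}{\otimes}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{Critical behaviour of the $4$-dimensional\\
$\varphi^4$ and Ising models at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-component $\varphi^4$ model on $\Z^4$, for every value of the
coupling constant, and the nearest-neighbour Ising model on $\Z^4$. We prove that
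the susceptibility at distance $\eps$ from the critical point is asymptotic to a
multiple of $\eps^{-1}(\log\eps^{-1})^{1/3}$. We also obtain asymptotic formulas
for the critical two-point function, the second-moment correlation length, the
specific heat and the renormalised coupling constant. Such formulas were
previously known only at weak coupling. The proof defines running coupling
constants as non-intersection probabilities of random currents, and derives
their one-loop flow from a new mixing estimate.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

In dimension four, the mean-field power laws of a short-range ferromagnet are
expected to be corrected by fractional powers of a logarithm. These powers were
computed in the physics literature \cite{LK,BGZ}, and they are predicted not to
depend on the strength of the interaction.

The existing proofs require the interaction to be weak. For the one-component
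$\varphi^4$ model with small coupling constant $g$, Gaw\c edzki and Kupiainen
\cite{GK} controlled the renormalisation group flow, and Hara and Tasaki
\cite{HT} obtained the logarithmic corrections. Bauerschmidt, Brydges and Slade
\cite{BBS} proved asymptotic formulas for the susceptibility and specific heat of
the $n$-component model, and suggested that these should hold for all $g>0$.
Later work covers critical correlation functions \cite{ST}, correlation lengths
of finite order \cite{BSTW}, the critical isotherm \cite{Loh} and finite-size
scaling \cite{Park}, in each case for small $g$.

At arbitrary coupling, and for the Ising model, the known results are bounds.
The susceptibility lies between multiples of $\eps^{-1}$ and
$\eps^{-1}\log\eps^{-1}$ \cite{Aiz,AG}, and the specific heat diverges at most
logarithmically \cite{Sok}. Aizenman and Duminil-Copin \cite{AD} proved that
scaling limits are Gaussian, and that the renormalised coupling constant is at
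most $(\log\eps^{-1})^{-c}$ for some $c>0$. Duminil-Copin and Panis \cite{DP}
determined the critical two-point function and the correlation length up to
logarithms, and Panis \cite{Pan} extended their Ising estimates to positive
magnetic field. None of these results identifies a logarithmic exponent.

In this paper we remove the weak coupling hypothesis for $n=1$, and we include
the Ising model. We prove the following.
\begin{enumerate}
\item The susceptibility diverges as $\eps^{-1}(\log\eps^{-1})^{1/3}$.
\item The critical two-point function is asymptotic to a multiple of $|x|^{-2}$,
and the second-moment correlation length diverges as
$\eps^{-1/2}(\log\eps^{-1})^{1/6}$.
\item The specific heat diverges as $(\log\eps^{-1})^{1/3}$, and the
renormalised coupling constant vanishes as $(\log\eps^{-1})^{-1}$.
\end{enumerate}
Our method depends on the switching lemma for random currents. It does not apply
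to $n\ge2$, where the problem remains open at strong coupling. We also do not
treat the exponential decay rate, the torus scaling limits of \cite{BBS}, or the
low temperature phase.

\subsection{Definition of model}

For $g>0$ and $\nu\in\mathbb R$, the $\varphi^4$ model has Hamiltonian
\[
 \sum_x\big(\tfrac14g\varphi_x^4+\tfrac12\nu\varphi_x^2
 +\tfrac12\varphi_x(-\Delta\varphi)_x\big),\qquad \varphi_x\in\mathbb R .
\]
Let $\nu_c$ be the infimum of the $\nu$ with finite susceptibility, and set
$\nu=\nu_c+\eps$. For the Ising model, $\varphi_x=\pm1$, the weight is
$\exp(\beta\sum_{x\sim y}\varphi_x\varphi_y)$, and we set $\beta=\beta_c-\eps$.
In both cases $\pair{\,\cdot\,}_\eps$ is the infinite volume limit with free
boundary conditions. For $\eps>0$, periodic boundary conditions give the same
correlation functions and susceptibility.

Let $G_\eps(x)=\pair{\varphi_0\varphi_x}_\eps$, and let $u_4$ be the fourth
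cumulant of the spins. The \emph{susceptibility}, \emph{correlation length} and
\emph{renormalised coupling constant} are
\[
 \chi=\sum_xG_\eps(x),\qquad \xi^2=\frac1\chi\sum_x|x|^2G_\eps(x),\qquad
 g_R=\frac{64}{\chi^2\xi^4}\sum_{x,y,z}|u_4(0,x,y,z)| .
\]
The \emph{specific heat} $c_H$ is the second $\eps$-derivative of the pressure.

\medskip\noindent\emph{Asymptotic notation.} We write $p\sim q$ if $p/q\to1$, and
$p\ls q$ if $p=O(q)$. Constants may depend on $g$, but not on $\eps$ or on the
parameters $j,N$ introduced below.

\subsection{Main results}

Each theorem holds on $\Z^4$, for the $\varphi^4$ model with any $g>0$ and for the
Ising model.

\subsubsection{Susceptibility}

\begin{theorem}\label{t:chi}
There exists $A>0$ such that, as $\eps\downarrow0$,
\[ \chi\sim A\,\eps^{-1}(\log\eps^{-1})^{1/3}. \]
\end{theorem}

For small $g$ this is the case $n=1$ of \cite[Theorem 1.1]{BBS}.

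\subsubsection{Two-point function}

\begin{theorem}\label{t:G}
There exists $Z>0$ such that
\[ G_0(x)\sim\frac{Z}{4\pi^2|x|^2}\quad(|x|\to\infty),\qquad
 \xi^2\sim\frac{8\chi}{Z}\quad(\eps\downarrow0). \]
Moreover, $\chi G_\eps(\lfloor\sqrt\chi\,y\rfloor)\to
Z(-\Delta_{\mathbb R^4}+Z)^{-1}(0,y)$ as $\eps\downarrow0$, locally uniformly in
$y\ne0$.
\end{theorem}

\subsubsection{Specific heat and renormalised coupling constant}

\begin{theorem}\label{t:cH}
As $\eps\downarrow0$,
\[ c_H\sim\frac{3Z^2}{32\pi^2A^2}(\log\eps^{-1})^{1/3},\qquad
 g_R\sim\frac{32\pi^2}{3\log\eps^{-1}} . \]
\end{theorem}

As $g\downarrow0$ one has $Z\to1$ and $A^3\sim9g/16\pi^2$, and the first formula
then reproduces the specific heat amplitude of \cite{BBS}.

\subsection{The approach}

The four-point cumulant measures the probability that two long random current
clusters meet. We decompose this event according to the first meeting point. The
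probability that a given point is first, as seen up to scale $j$, defines a
running coupling constant $\lambda_j$. The probability that two arms issuing from
one edge avoid each other up to scale $j$ defines a second constant $\kappa_j$,
which controls $\partial_\eps\chi^{-1}$. With $\bb$ the truncated bubble diagram,
we prove a discrete form of the one-loop equations of \cite{LK,BGZ}:
\[ d\lambda=-3\lambda^2\,d\bb,\qquad d\kappa=-\lambda\kappa\,d\bb . \]
They give $\kappa\asymp\bb^{-1/3}$. The improved tree bound of \cite{AD} supplies
the initial smallness of $\lambda$, and so replaces the hypothesis that $g$ is
small.

The main tool is Proposition~\ref{p:mix}. It shows that a current mixes across an
annulus of radii $r$ and $r\exp((\log r)^\theta)$, with an error smaller than every
power of $1/\log r$. The idea of cutting a current by switching at a typical point
of its cluster is taken from the mixing theorem of \cite{AD}, which needs much
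wider annuli and has a larger error. One-arm estimates related to
Lemma~\ref{l:cross} appear in \cite{EGPS}. The overall strategy is inspired by
Lawler's analysis of the four-dimensional loop-erased walk \cite{Law}, and is
similar in spirit to Hutchcroft's work on long-range percolation \cite{Hut}.

Section~\ref{s:el} collects known results, Section~\ref{s:sep} proves the mixing
estimate, and Section~\ref{s:rg} derives the flow. The theorems are proved in
Section~\ref{s:pf}.

\section{Elements of the approach}\label{s:el}

\subsection{Known estimates}

Let $B(r)=[-r,r]^4$, $\Gamma(x)=(1+|x|)^{-2}$,
$\chi_r=\sum_{x\in B(r)}G_\eps(x)$ and $\bb(r)=\sum_{x\in B(r)}G_0(x)^2$.
Reflection positivity gives the infrared bound, a gradient bound, and the
sliding-scale infrared bound \cite[Section 5]{AD}: uniformly in small $\eps\ge0$,
for $1\le r\le R$ and $x\ne0$,
\begin{equation}\label{e:IR}
 G_\eps\ls\Gamma,\qquad|\nabla G_\eps|\ls\Gamma^{3/2},\qquad
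 \frac{\chi_R}{R^2}\ls\frac{\chi_r}{r^2},\qquad
 G_\eps(x)\ls\frac{\chi_{|x|}}{|x|^4}.
\end{equation}
By the Cauchy--Schwarz inequality,
$\chi_\rho^2\rho^{-4}\ls\rho^{-1}\sum_{y\in B(\rho)}(1+|y|)G_0(y)^2$. We sum over
dyadic $\rho\le r$ and use \eqref{e:IR}, to obtain
\begin{equation}\label{e:z}
 \frac{\chi_R^2}{R^4}+\frac{G_\eps(x)^2}{\Gamma(x)^2}\ls\frac{\bb(r)}{\log r}
 \qquad(R,|x|\ge r\ge2).
\end{equation}
From \cite{DP} we use
\begin{equation}\label{e:DP}
 G_0(x)\gtrsim\frac{\Gamma(x)}{\log(2+|x|)},\qquad \bb(\infty)=\infty,\qquad
 G_\eps(x)\ls\Gamma(x)e^{-|x|/L_\eps},
\end{equation}
where $L_\eps=\eps^{-1/2}(\log\eps^{-1})^C$. The last bound is adapted to our
parametrisation in Appendix~\ref{s:app}. With the Lebowitz inequality it gives
$-\partial_\eps G_\eps\ls\|G_\eps\|_2^2\ls\log\eps^{-1}$, so that
\begin{equation}\label{e:close}
 0\le G_0-G_\eps\ls\eps\log\eps^{-1}.
\end{equation}
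Finally, by \cite[Theorem 1.3 and Section 7]{AD}, there is $c_0\in(0,1]$ such that
at $\eps=0$, for points at mutual distances at least $r$,
\begin{equation}\label{e:AD}
 |u_4(x_1,\dots,x_4)|\ls\bb(r)^{-c_0}\sum_w\prod_{l=1}^4G_0(w-x_l).
\end{equation}
(For $\varphi^4$, some factors in \cite{AD} are evaluated at neighbours of $w$.
This only changes the constant.)

\subsection{Reduction to Ising spins}

We use the Griffiths--Simon approximation \cite{SG}. Replace each site by $N$
\emph{vertices}, carrying spins $\sigma=\pm a$ with $a^4=N/3g$, and let $\varphi_x$
be their average. The weight is $\exp(a^{-2}\sum_{uv}J^*_{uv}\sigma_u\sigma_v)$,
where $J^*_{uv}=a^2/N^2$ between neighbouring sites, and
$J^*_{uv}=1/N-(\nu+8)a^2/N^2$ within a site. For the Ising model, take $N=a=1$ and
$J^*=\beta$. An edge is \emph{thermal} if its coupling depends on $\eps$. In both
models $\sum_vJ^*_{uv}\ls1$, and a thermal coupling has derivative $-a^2/N^2$.

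Fix $\eps>0$. The finite-size criterion of Appendix~\ref{s:app} is stable under
this approximation. Hence, as $N\to\infty$, the correlation functions converge
with uniform exponential decay. We take $N$ so large, depending on $\eps$, that
approximation errors may be ignored, and we let $N\to\infty$ in the final
inequalities.

We write $\int_w=N^{-1}\sum_w$ for a sum over vertices. We set
$\Gamma(u,v)=\Gamma(u-v)$ for distinct vertices and $\Gamma(u,u)=a^2$. Since
$a^4/N\ls1$, the diagonal contributes only a constant to $\int_v\Gamma(u,v)$ and
$\int_v\Gamma(u,v)^2$.

An \emph{environment} is a family of couplings $0\le J\le J^*$. We call $J^*$
\emph{standard}, and omit it from the notation. The environment $J\sm T$ is
obtained by setting to zero all couplings at vertices of $T$. Let
$G_J(u,v)=\pair{\sigma_u\sigma_v}_J\ls\Gamma(u,v)$, with $G_{J\sm T}(u,v)=0$ if $u$
or $v$ is in $T$.

\subsection{Random currents}

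We recall standard facts from \cite{Aiz,AF,ADS}. They hold in infinite volume
because the model is subcritical. A current $n$ is a function from edges to
$\mathbb N_0$, viewed as a multigraph. Its set of sources $\partial n$ consists of
the vertices of odd degree. Let
\[
 \mu_J^A(n)=\frac{a^{|A|}}{Z_J}\,1_{\partial n=A}\prod_e\frac{J_e^{n_e}}{n_e!},
\]
where $Z_J$ makes $\mu_J^\no$ a probability measure. Thus $\mu_J^{xy}$ has total
\emph{weight} $G_J(x,y)$. For a pair of currents, $m$ denotes their sum, $S$ the set
of vertices connected in $m$ to a source, and $\one_w=a^21_{w\in S}$.

The switching lemma permits sources to be moved between two currents along a path
of $m$, without changing $m$. The environments may differ, provided that the path
uses edges common to both. In particular,
\begin{equation}\label{e:sw}
 \mu_J^{xy}\ox\mu_J^\no[\one_wF(m)]=\mu_J^{xw}\ox\mu_J^{wy}[F(m)].
\end{equation}
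Let $U_J(u,x;v,y)$ and $H_J(u,x;v,y)$ be the weights, under
$\mu_J^{ux}\ox\mu_J^{vy}$, of the events that $u$ and $v$ are connected and not
connected. Then $U_J=-u_4/2$, and
\begin{align}
 \pair{\sigma_u\sigma_v;\sigma_x\sigma_y}_J&=H_J(u,x;v,y)+H_J(u,y;v,x),\label{e:en}\\
 H_J(u,x;v,y)&=G_J(u,x)G_J(v,y)-U_J(u,x;v,y)
 =\mu_J^{ux}\ox\mu_J^\no[G_{J\sm S}(v,y)].\label{e:H}
\end{align}
Camia, Jiang and Newman \cite{CJN} proved that $U_J$ is increasing in $J$. Thus
\eqref{e:AD} bounds $U_J$ in every environment. We also use the Aizenman--Graham
inequality \cite{AG}:
\begin{multline}\label{e:AG}
 U(t,z;x,y)\ls a^{-4}\sum_{u,v}J^*_{uv}\pair{\sigma_u\sigma_v;\sigma_x\sigma_y}
 G(v,t)G(v,z)\\
 +a^{-2}G(x,y)\big(G(x,t)G(x,z)+G(y,t)G(y,z)\big).
\end{multline}

Let $\mathcal C$ be the cluster of $w$ for two sourceless currents. The weight of
$\{w\notin S\}$ under $\mu_J^{ux}\ox\mu_J^{vy}$ is
$\E[G_{J\sm\mathcal C}(u,x)G_{J\sm\mathcal C}(v,y)]$. Since both factors are at most
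their values in $J$, \eqref{e:sw} gives, as in \cite[Appendix A]{AD},
\begin{align}
 \mu_J^{ux}\ox\mu_J^{vy}[\one_w]&\le G_J(u,w)G_J(w,x)G_J(v,y)
 +G_J(u,x)G_J(v,w)G_J(w,y),\label{e:1pt}\\
 \mu_J^{xy}\ox\mu_J^\no[\one_u\one_w]&\le G_J(x,u)G_J(u,w)G_J(w,y)
 +G_J(x,w)G_J(w,u)G_J(u,y).\label{e:2pt}
\end{align}

The \emph{backbone} of a current with sources $x,y$ is explored as follows. Starting
at $x$, test the untested edges at the present vertex in a fixed order, traverse
the first odd one, and repeat until no untested edge is available. This happens at
$y$. Given a partial exploration $\omega$, the untested edges carry a current with
sources at the tip and at $y$. The weight of $\omega$ is the corresponding two-point
function, multiplied by
\begin{equation}\label{e:rho}
 \rho_J(\omega)=\mu_J^\no[\text{all tested edges are even}]
 \prod_{e\text{ traversed}}\tanh J_e .
\end{equation}
The first factor is decreasing in $J$, by Griffiths' inequality. Hence
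$G_J(x,y)-G_{J\sm T}(x,y)$ is at most the weight of backbones that meet $T$. The
\emph{chain rule} states that the backbones which traverse the edges
$p_1p_1',\dots,p_kp_k'$ in this order have weight at most
\begin{equation}\label{e:chain}
 G_J(x,p_1)G_J(p_1',p_2)\cdots G_J(p_k',y)\prod_{l}a^{-2}J_{p_lp_l'} .
\end{equation}

\subsection{Scales}

Fix $\theta=c_0/2$ and $\sigma=c_0/4$, and set
\[
 r_j=\lfloor\exp(j^{1+\theta})\rfloor,\qquad B_j=B(r_j),\qquad
 A_{i,k}=B_k\sm B_i,\qquad\bb_j=\bb(r_j).
\]
We call $A_{j,j+1}$ a \emph{window}, and we ignore shifts of its boundary by one
lattice step. Let $j_\eps$ be the largest $j$ with $r_{j+30}\le\eps^{-1/2}$. In what
follows, $j$ is large and $j\le j_\eps$.

A quantity is \emph{negligible} if it is $O(j^{-p})$ for every $p$. We write $\eta$
for any such quantity. By \eqref{e:z}--\eqref{e:close},
$\bb_{j+1}-\bb_j\ls\bb_j/j$, and on $B_{j+29}$ we have
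$G=G_0(1+O(e^{-j^\theta}))\ge j^{-C}\Gamma$.

\section{Separation of scales}\label{s:sep}

\subsection{Crossings of annuli}

Let $\tau=a^2/(N^2J^*_e)$ for $e$ thermal. The \emph{length} of a set of edges is
$\tau$ times the number of its thermal edges. A \emph{shell} is a set
$B(2\rho)\sm B(\rho)$ with $\rho\le\eps^{-1/2}$. A crossing of the shell is
\emph{short} if its length is less than $\rho^2(\log\rho)^{-C_1}$.

\begin{lemma}\label{l:len}
If $C_1$ is large, then in every environment the backbones that contain a short
crossing of a given shell have weight $O(\rho^{-200}\Gamma(x,y))$.
\end{lemma}

\begin{proof}
Let $t=\rho^{-2}(\log\rho)^{C_1}$, and multiply all thermal couplings by $1-t\tau$.
The result is at most the standard environment with parameter $t$. By \eqref{e:DP},
its two-point function at distance $\rho/2$ is $O(\rho^{-300})$. By \eqref{e:rho},
the operation lowers the weight of a piece of backbone of length at most $1/t$ by at
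most a bounded factor. Now sum over the two inter-site edges at the ends of the
crossing, and use the chain rule with this bound for the middle piece.
\end{proof}

Let $\mathbb A=B(R)\sm B(r)$ with $\sqrt R\le r\le R\le\eps^{-1/2}$. We write
${\sf e}=(\log R)^C(r/R)^c$, with constants that may change. A \emph{crossing
cluster} is a cluster of the restriction to $\mathbb A$ that meets both boundaries.
A current is an \emph{arm} if it has one source on each side of $\mathbb A$. We set
$\Gamma(\no)=1$.

\begin{lemma}\label{l:cross}
Consider two currents whose environments agree in $\mathbb A$, and whose source sets
$A_1,A_2$ have size $0$ or $2$ and avoid $\mathbb A$. The following hold outside an
event of weight ${\sf e}\,\Gamma(A_1)\Gamma(A_2)$.

(i) The backbone of an arm crosses $\mathbb A$ exactly once, and other backbones do
not cross it.

(ii) Each crossing cluster of $m$ contains the crossing made by an arm.
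\end{lemma}

\begin{proof}
(i) A backbone that violates (i) crosses a shell of radius comparable to $r$ or $R$
on the side away from its sources, or, in the case of an arm, crosses the outer shell
and later the inner one. By Lemma~\ref{l:len}, we may bound the indicator of each
such crossing by its length times $\rho^{-2}(\log\rho)^{C_1}$. We sum
\eqref{e:chain} over the marked thermal edges. Up to logarithms, this gives $R^{-2}$
if both sources are inside, $r^2\Gamma(x)\Gamma(y)$ if both are outside, and
$(r/R)^2\Gamma(y)$ for an arm with outer source $y$. Each bound is at most
${\sf e}\,\Gamma(x,y)$.

(ii) Suppose first that both currents are sourceless. We allow the environment of the
first to be obtained from that of the second, in $\mathbb A$, by deleting edges, and
we consider only connections in $\mathbb A$ by common edges. Let $e=pp'$ and $f=qq'$.
We remove one copy of each edge and switch along a connection between them. For
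$F\ge0$ this gives
\begin{equation}\label{e:two}
 \mu^\no\ox\mu^\no[m_em_fF(m);\,e\leftrightarrow f]\ls
 a^{-4}J_eJ_f\sum\mu^{pq}\ox\mu^{p'q'}[F(m+e+f)],
\end{equation}
where the sum is over the ways of naming the endpoints.

Call a cluster heavy if it has length at least $\rho^2(\log\rho)^{-C_1}$ in both the
innermost and the outermost shell. We apply \eqref{e:two} with $e,f$ inter-site edges
on the two boundaries, and with $F$ the indicator that no cluster is heavy. On the
right-hand side, the backbone from $p$ to $q$ crosses $\mathbb A$ by common edges. So,
by Lemma~\ref{l:len}, a crossing without a heavy cluster has probability
$O(R^{-50})$. Next we sum \eqref{e:two}, with $F=1$, over thermal edges in the two
shells. By Markov's inequality, a heavy cluster exists with probability at most
$(\log R)^Cr^{-2}R^{-2}\cdot r^4R^4\cdot R^{-4}\le{\sf e}$.

In the general case, divide $\mathbb A$ into five annuli of equal ratio, and explore
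the backbones. By (i), only the crossings made by arms reach the middle three annuli.
What remains of each current is sourceless. Reveal the clusters of the first remainder
that meet either backbone, and let $\mathcal C$ be their union with the backbones. By
the sourceless case, we may assume that these clusters cross neither the second nor the
fourth annulus. Then every vertex of $\mathcal C$ in the third annulus is joined in
$\mathbb A$ to the crossing of an arm. So a cluster that violates (ii) crosses the
third annulus while avoiding $\mathcal C$. Given $\mathcal C$, the two remainders are
sourceless and their environments are nested, so this has probability at most
${\sf e}$.
\end{proof}

We record two consequences. Both hold outside an event of negligible weight, relative
to $\Gamma(A_1)\Gamma(A_2)$.

First, suppose that each current with sources is an arm. Then $S$ is \emph{local}: its
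part in an annulus is determined by $m$ in that annulus enlarged by one window on each
side. Indeed, a vertex of the annulus belongs to $S$ exactly when it is joined, within
the enlarged annulus, to the boundary. The same holds for a box or its complement.

Second, consider two arms from $u$ to $x$ and from $v$ to $y$. Let $E_k$ be the event
that $u$ and $v$ are not connected within $B_k$, and let $D_{i,k}$ be the event that
$A_{i,k}$ has two crossing clusters. Let $D_{i,\infty}$ be the event that $x$ and $y$
are not connected outside $B_i$. Then
\begin{equation}\label{e:ED}
 E_k=E_{i+1}\cap D_{i,k}\qquad(i<k\le\infty).
\end{equation}
To see this, note that the window $A_{i,i+1}$ has no crossing clusters other than
those of the two arms. Each is joined to its inner source within $B_{i+1}$, and to its
outer source outside $B_i$. A shortest path between them cannot cross the window, so
it lies in $B_{i+1}$ or outside $B_i$.

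\subsection{Change of environment}

\begin{lemma}\label{l:dec}
Suppose that $n$ is not an arm and has no source in $\mathbb A$. Let $f,\tilde f$ be
bounded by $1$, and depend on $n$ in $B(r)$ and outside $B(R)$ respectively. Then, up
to ${\sf e}\,\Gamma(A)$, the integral $\mu_J^A[f\tilde f]$ is the product of the
integrals of $f$ and of $\tilde f$. In each of these, the sources on the opposite side
of $\mathbb A$ are removed, and the environment on the opposite side may be changed
arbitrarily.
\end{lemma}

\begin{proof}
Work in finite volume. Add a sourceless current in an environment $J'$ that agrees
with $J$ in $\mathbb A$. If $m$ does not cross $\mathbb A$, exchange the two currents
outside $B(r)$ and the clusters that meet $B(r)$. This is a weight-preserving bijection
onto the non-crossing pairs for the two environments with exchanged exteriors. By
Lemma~\ref{l:cross}, crossing pairs can be ignored on both sides. The case $A=\no$,
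$f=\tilde f=1$ shows that the products of the normalising constants agree up to a
factor $1+O({\sf e})$.
\end{proof}

\begin{lemma}\label{l:del}
Let $J'\le J$ and $0\le f\le1$. Suppose that the edges on which $f$ depends are
separated by windows from those on which $J'\ne J$.

(a) We have $\mu^{xy}_{J'}[f]\le\mu^{xy}_J[f]+\eta\Gamma(x,y)$.

(b) Suppose that $J'\ne J$ only in $A_{i,k}$, that $x\in B_{i-1}$ and
$y\notin B_{k+1}$, and that $f$ does not depend on $A_{i-1,k+1}$. Then
$\mu_{J'}^{xy}[f]=\mu_J^{xy}[f\psi]+\eta\Gamma(x,y)$. Here $\psi\in[0,1]$ is a function
of the current in $A_{i-1,k+1}$, determined by $J,J'$ in $A_{i-2,k+2}$.
\end{lemma}

\begin{proof}
Split each edge into two parallel edges, with couplings $J'$ and $J-J'$. Let $n,n'$ be
currents in $J,J'$, and let $m'$ be the part of $m=n+n'$ on edges of the first kind.
By the switching lemma, $m$ has the same distribution under
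$\mu_J^\no\ox\mu_{J'}^{xy}$ as under $\mu_J^{xy}\ox\mu_{J'}^\no$ restricted to the event
that $x\leftrightarrow y$ in $m'$.

Given $m$, compare $n'$ in the first measure with $n$ in the second, on the support of
$f$. Each is uniform on a coset of the space $\mathcal V$ of restrictions of even
subgraphs of $m'$. The cosets coincide if, in the first measure, the restriction of $n$
lies in $\mathcal V$. This is so when the sourceless current $n$ crosses none of the
separating windows. Hence
\[
 \mu_{J'}^{xy}[f]=\mu_J^{xy}\ox\mu_{J'}^\no[f(n);\,x\leftrightarrow y\text{ in }m']
 +\eta\Gamma(x,y),
\]
which proves (a). In case (b), we apply Lemma~\ref{l:cross} in the windows $A_{i-1,i}$
and $A_{k,k+1}$. It shows that the last event can be replaced by the event that $m'$
crosses $A_{i-1,k+1}$. Let $\psi$ be the probability of this event given $n$, and apply
Lemma~\ref{l:dec} to $n'$.
\end{proof}

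\subsection{Mixing for an arm}

\begin{prop}\label{p:mix}
Let $J$ be standard in $A_{j,j+1}$, and let $x\in B_j$ and $y\notin B_{j+1}$. Let
$f,\tilde f$ be bounded by $1$, and depend on the current in $B_j$ and outside $B_{j+1}$
respectively. Then
\begin{equation}\label{e:mix}
 \mu_J^{xy}[f\tilde f]=[f]\;\mu^{0y}_{J^{\rm out}}[\tilde f]+\eta\Gamma(y),\qquad
 [f]=\frac{\mu^{xy_0}_{J^{\rm in}}[f]}{G(0,y_0)} .
\end{equation}
Here $J^{\rm in}$ is $J$ made standard outside $B_j$, $J^{\rm out}$ is $J$ made standard
inside $B_{j+1}$, and $y_0$ is a fixed point just outside $B_{j+1}$.
\end{prop}

We call $[f]$ the \emph{inner factor}. It depends only on $f$, $x$ and the restriction
of $J$ to $B_j$. If that restriction is standard, then $[1]=1+\eta$. For several arms,
we apply \eqref{e:mix} to one current at a time, and use the same notation.

\begin{proof}
Divide the window into about $j^{\theta/2}$ annuli of ratio $\exp(j^{\theta/2})$. For
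each of them, ${\sf e}\le\exp(-cj^{\theta/2})$; we call such quantities \emph{tiny}. Let
$Q_1,Q_2,\dots$ be every tenth annulus, in increasing order, with ten left unused at each
end. Add a sourceless current in the environment $J$, and define
\[
 X_i=\frac1{\chi^{(i)}}\int_{w\in Q_i}\one_w,\qquad\chi^{(i)}=\int_{w\in Q_i}G(0,w).
\]

\emph{Step 1: localisation.} For even $k$, switching gives
$\mu_J^{xy}\ox\mu_J^\no[\prod_{l\le k}\one_{w_l}]\le
\pair{\sigma_x\sigma_y\prod\sigma_{w_l}}\pair{\prod\sigma_{w_l}}$. The Gaussian
inequality \cite{New} bounds the product by diagrams that consist of one path from $x$
to $y$ and some cycles. Hence $X_i^k$ has integral at most $j^{C_k}\Gamma(y)$. We may
therefore truncate $X_i$ at $\exp(j^{\theta/4})$ when convenient. By
Lemma~\ref{l:cross}, we may also regard $X_i$ as a function of $m$ in $Q_i$ and the two
adjacent annuli. In a product of boundedly many factors, these changes are negligible.

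Given $m$, the arm is a uniform subgraph of $m$ with sources $x,y$. Suppose that the first
annulus has a unique crossing cluster. Take any subgraph of $m$, inside the outer boundary
of that annulus, which has even degree away from that boundary. It decomposes into cycles
and paths, and each path that meets $B_j$ can be closed up within the crossing cluster. So
its restriction to $B_j$ is also the restriction of an even subgraph supported inside that
boundary. (This is the separation argument for uniform even subgraphs; see \cite{HKK}.) The
same applies to the last annulus. Thus we may replace $f\tilde f$ by $f_1(m)f_2(m)$, where
$f_1$ depends on $m$ up to the first annulus and $f_2$ on $m$ from the last annulus onwards.

\emph{Step 2: products.} Let $i_1<\dots<i_k$ with $k\ge2$. In the integral of
$f_1X_{i_1}\cdots X_{i_k}f_2$, apply \eqref{e:sw} at the point $w_k\in Q_{i_k}$. The
resulting currents have sources $\{x,w_k\}$ and $\{w_k,y\}$. The first is not an arm for
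annuli beyond $Q_{i_k}$, and the second is not an arm for annuli before it. By
Lemma~\ref{l:dec}, the integral factorises. We repeat this at $w_{k-1},\dots,w_1$. By the
gradient bound, each resulting factor $G(w_l,w_{l+1})$ equals $G(0,w_{l+1})$ up to a tiny
relative error. Therefore
\begin{equation}\label{e:prod}
 \mu_J^{xy}\ox\mu_J^\no[f_1X_{i_1}\cdots X_{i_k}f_2]=I_{i_1}O_{i_k}+\eta\Gamma(y),
\end{equation}
where
\[
 I_i=\frac1{\chi^{(i)}}\int_{Q_i}\mu^{xw}_{J^{\rm in}}\ox\mu^\no_{J^{\rm in}}[f_1],\qquad
 O_i=\frac1{\chi^{(i)}}\int_{Q_i}G(0,w)\,
 \mu^{wy}_{J^{\rm out}}\ox\mu^\no_{J^{\rm out}}[f_2].
\]

\emph{Step 3: concentration.} In this step the environment is standard. The inner source
$q$ lies within the first three annuli, and the outer source is integrated over a shell
$\Sigma$ in the third annulus from the end. Let $\E$ denote the resulting integral, divided
by $\int_\Sigma G(0,y)$. By Step 2, and by \eqref{e:sw} when $k=1$,
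\begin{equation}\label{e:orth}
 \E[X_{i_1}\cdots X_{i_k}]=1+\eta .
\end{equation}
Fix a group of $M\asymp j^{\theta/2}$ consecutive indices, and let $0<s<1$. Let
$F_i(q)=\E\exp(-s\sum_{l\ge i}X_l)$, with $l$ restricted to the group. We claim that
\begin{equation}\label{e:rec}
 F_i(0)\le(1-s+Cs^2)F_{i+1}(0)+\text{tiny}.
\end{equation}

First, $F_{i+1}(w)=F_{i+1}(0)+\text{tiny}$ for $w$ in or before $Q_i$. Indeed, translation
by $-w$ changes $\Sigma$ and the $Q_l$ with $l>i$ by boundary layers of tiny relative volume,
and \eqref{e:sw} bounds the effect of these layers.

Next, $\exp(-s\sum_{l>i}X_l)$ is the probability that $S$ avoids an independent Poisson set.
Let $\mathcal C$ be the cluster of that set for two sourceless currents. Conditioning on
$\mathcal C$ shows that the exponential weight amounts to placing $S$ in the environment
$J^*\sm\mathcal C$. In that environment, we use $e^{-sX_i}\le1-sX_i+s^2X_i^2/2$, together
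with \eqref{e:sw} and \eqref{e:2pt}.
\begin{itemize}
\item In the linear term, we may replace $G_{J^*\sm\mathcal C}(0,w)$ by $G(0,w)$. By
\eqref{e:sw}, their mean difference is at most
$\sum_{l>i}(\chi^{(l)})^{-1}\int_{v\in Q_l}G(0,v)G(v,w)$, which is tiny relative to
$G(0,w)$. So this term is $-sF_{i+1}(0)+\text{tiny}$.
\item The quadratic term is at most $Cs^2F_{i+1}(0)+\text{tiny}$, since
$\int_{v\in Q_i}G(w,v)\ls\chi^{(i)}$ by \eqref{e:IR}.
\end{itemize}
This proves \eqref{e:rec}.

Let $Y$ be the average of the $X_i$ over the group, and let $\zeta=M^{-1/4}$. With
$s=c\zeta$, \eqref{e:rec} and Markov's inequality show that $\{Y<1-\zeta\}$ is negligible.
Off this event, $|1-Y|\le Y-1+2\zeta$. For $k$ disjoint groups, \eqref{e:orth} now gives
\begin{equation}\label{e:conc}
 \E\prod_{l=1}^k|1-Y_l|\le\E\prod_{l=1}^k(Y_l-1+2\zeta)+\eta=(2\zeta)^k+\eta .
\end{equation}

\emph{Step 4: general $J,x,y$.} Let $F(m)$ be the localised and truncated product in
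\eqref{e:conc}. By Lemma~\ref{l:len}, we may insert $j^C\rho^{-2}$ times the length of the
backbone in $\Sigma$, where $\rho$ is the radius of $\Sigma$. For a thermal edge $pp'$, we
remove the traversed copy and switch along the backbone from $x$ to $p$. This gives
\[
 \tau\,\mu_J^{xy}\ox\mu_J^\no[F;\text{ the backbone traverses }pp']
 \le N^{-2}\mu_J^{xp}\ox\mu_J^{p'y}[F].
\]
By Lemma~\ref{l:dec}, we can replace the second current by a sourceless one, at the cost of
the factor $G_J(p',y)\ls\Gamma(y)$. We can also make the exterior environment standard. We
repeat the argument with a shell in the third annulus. The result is
\begin{equation}\label{e:tr}
 \mu_J^{xy}\ox\mu_J^\no[F]\le\big(j^C\sup_q\E F+\eta\big)\Gamma(y),
\end{equation}
with $C$ independent of $k$.

\emph{Step 5: conclusion.} Take $2k$ successive groups, and let $\Pi=\prod_{l\le k}(1-Y_l)$
and $\Pi'=\prod_{l>k}(1-Y_l)$. By \eqref{e:conc}--\eqref{e:tr}, insertion of
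$(1-\Pi)(1-\Pi')$ changes $\mu_J^{xy}[f\tilde f]$ by $O(j^C\zeta^k)\Gamma(y)$. Each of $1-\Pi$
and $1-\Pi'$ is a linear combination of non-empty products of distinct $X_i$, and its
coefficients have absolute sum at most $2^k$. So \eqref{e:prod} gives
\[
 \mu_J^{xy}[f\tilde f]=I(f,x,J^{\rm in})\,O(\tilde f,y,J^{\rm out})+O(j^C\zeta^k)\Gamma(y),
\]
with $|I|\ls1$ and $|O|\ls\Gamma(y)$. We apply this also to $G(0,y_0)$,
$\mu^{xy_0}_{J^{\rm in}}[f]$ and $\mu^{0y}_{J^{\rm out}}[\tilde f]$, and eliminate $I$ and $O$.
Since $G(0,y_0)\ge j^{-C}\Gamma(y_0)$ and $k$ is arbitrary, \eqref{e:mix} follows.
\end{proof}

\section{Renormalisation group map}\label{s:rg}

\subsection{Running coupling constants}

Order the sites lexicographically, and order the vertices within each site uniformly at
random. We average over this order without comment. Let $S_{<w}$ be the part of $S$ that
precedes $w$. For an environment $K$, let $K_s$ be $K$ with the couplings at $w$ multiplied
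by $s$, and set
\[
 h_w(K;x,y)=\frac N{a^4}\int_0^1ds\sum_vK_{wv}
 \big(H_{K_s}(w,x;v,y)+H_{K_s}(w,y;v,x)\big).
\]
Then $h_w\ls\Gamma(w,x)\Gamma(w,y)$. By \eqref{e:en}, deletion of $w$ lowers $G_K(x,y)$ by
$a^2h_w/N$. We delete the vertices of $S$ in order, and obtain
\begin{equation}\label{e:tel}
 G_J(x,y)-G_{J\sm S}(x,y)=\int_w\one_w\,h_w(J\sm S_{<w};x,y).
\end{equation}
With \eqref{e:sw} and \eqref{e:H}, this gives the exact formula
\begin{equation}\label{e:V}
 U_J(p_1,p_2;p_3,p_4)=\int_wV_J(w),\qquad
 V_J(w)=\mu_J^{wp_1}\ox\mu_J^{wp_2}\big[h_w(J\sm S_{<w};p_3,p_4)\big].
\end{equation}
Similarly, with $v$ summed over the thermal neighbours of the vertex $0$,
\begin{equation}\label{e:Phi}
 -\partial_\eps G(x,y)=\int_w\Phi(x-w,y-w),\qquad\Phi(x,y)=\frac1N\sum_vH(0,x;v,y).
\end{equation}

We now truncate at scale $j$. Let $[E_j]^v_K$ be the inner factor of the event $E_j$ for arms
from $0$ and $v$, in the environment $K$. For a set $T$, let $K=J^*\sm(T\cap B_{j+1})$, and
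define
\[
 \alpha_j(T)=\frac{2N}{a^4}\int_0^1ds\sum_vK_{0v}[E_j]^v_{K_s},\qquad
 \lambda_j=[\alpha_j(S_{<0})],\qquad\kappa_j=\frac1N\sum_{v\text{ thermal}}[E_j]^v .
\]
The inner factor in $\lambda_j$ is that of two arms from $0$, with $S\cap B_{j+1}$ in its local
form. All three quantities are non-negative and bounded. By Lemma~\ref{l:del}(a),
$\lambda_{j+1}\le\lambda_j+\eta$, and clearly $\kappa_{j+1}\le\kappa_j+\eta$.

Let $\alpha_j^w$ be the translate of $\alpha_j$ to $w$. If $J$ is standard in $w+B_{j+2}$ and
$x,y$ lie outside this box, then Lemma~\ref{l:del}(a) and \eqref{e:mix} give
\begin{equation}\label{e:hup}
 h_w(J\sm T;x,y)\le\alpha_j^w(T)\,G(w,x)G(w,y)+\eta\,\Gamma(w,x)\Gamma(w,y).
\end{equation}

\subsection{Test vertices and diagrams}

We compare $V$ with a vertex whose four arms start far apart. Fix $u_1,u_2\in B_{j-10}$, at
distance of order $r_{j-10}$ from each other and from $0$. Fix $u_3,u_4\in B_{j-7}$ in the same
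way, at distances of order $r_{j-7}$. Arm $l$ runs from $u_l$ to $p_l$. We abbreviate
$\mu^l=\mu^{u_lp_l}$ and $U_{ll'}=U(u_l,p_l;u_{l'},p_{l'})$, and similarly for $G_l$ and $H_{ll'}$.
The \emph{test vertex} is
\[
 W_J=\mu_J^1\ox\mu_J^2\big[H_{J\sm S_{<0}}(u_3,p_3;u_4,p_4)\big].
\]
Let $S_1$ be the cluster of $u_1$, and let $\mathcal D$ be the event that $u_2\notin S_1$.
Conditioning on $S_1$ and using \eqref{e:H} gives
\begin{equation}\label{e:three}
 \mu_J^1\ox\mu_J^2[G_{J\sm S}(u_3,p_3);\mathcal D]
 =\mu_J^1\ox\mu_J^\no[H_{J\sm S_1}(u_2,p_2;u_3,p_3)].
\end{equation}
By \eqref{e:H} and the monotonicity of $U$, the right-hand side is at least
$\prod_{l\le3}G_J(u_l,p_l)-U_{12}G_3-U_{13}G_2-U_{23}G_1$. The same holds with arm $4$ in place
of arm $3$. Consequently,
\begin{equation}\label{e:def}
 0\le\prod_lG_J(u_l,p_l)-W_J\ls\sum_{l<l'}U_{ll'}\prod_{l''\ne l,l'}G_{l''}.
\end{equation}

Let $j\le k\le2j$ with $k\le j_\eps$, and put $R=r_{k+11}$ and $\ell=k-j+1$. A bar indicates
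that each outer source is integrated over $B(R)$, with a factor $\chi_R^{-1}$. An outer leg of
a diagram then becomes
\[
 \gamma(w)=\chi_R^{-1}\int_{p\in B(R)}G(w,p)\ls\min\{1,R^2|w|^{-2}\},
\]
by \eqref{e:IR}, and $\gamma=1+\eta$ on $B_k$. We use two rules to estimate diagrams with one or
two internal vertices.

\smallskip\noindent\emph{Short lines.} Suppose that the fixed points of the diagram are at mutual
distances at least $r_{i+1}$, where $i=j-O(1)$. Then configurations in which some line is shorter
than $r_i$ are negligible, even if all lines are replaced by $\Gamma$. Indeed, the short line
integrates to $O(r_i^2)$, and the rest of the diagram is $O(j^Cr_{i+1}^{-2})$.

\smallskip\noindent\emph{Bubbles.} By \eqref{e:z}, the square of any other line integrates over
$B(R)$ to $O(\ell\bb_j/j)$. Because of $\gamma$, vertices beyond $B(R)$ contribute no more than
this. So, by the Cauchy--Schwarz inequality, each internal vertex of the barred diagrams below
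costs a factor $O(\ell\bb_j/j)$.

\smallskip
Let $d_j=\max_{l<l'}\bar U_{ll'}$, evaluated with $k=j$. By \eqref{e:AD}, these rules, and
$\bb_j\ls j^{1+\theta}$,
\begin{equation}\label{e:d0}
 d_j\ls\bb_j^{1-c_0}/j\ls j^{-2\sigma}.
\end{equation}

\subsection{Factorisation of the vertex}

\begin{prop}\label{p:cut}
Let $J$ be standard in $B_{j+10}$, let $p_1,\dots,p_4\notin B_{j+10}$, and let
$\mathcal G=\prod_lG(0,p_l)$. Up to errors $\eta\prod_l\Gamma(p_l)$,
\begin{equation}\label{e:cut}
 V_J(0)\le\lambda_j\mathcal G,\qquad V_J(0)=\lambda_jW_J+O(\lambda_{j-6}d_j)\mathcal G .
\end{equation}
The same statements hold for $\Phi(p_3,p_4)$, with $\kappa$, $H_{34}$ and $G(0,p_3)G(0,p_4)$ in
place of $\lambda$, $W_J$ and $\mathcal G$.
\end{prop}

\begin{proof}
We omit negligible errors. Let $T=S_{<0}$ and $T_2=T\cap A_{j+1,j+4}$. Let $\Theta_T$ be the
product measure of the two currents that define $H$, in the environment with $T$ deleted. Let
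$\E$ denote all other sums and integrals in $V_J(0)$. Thus $V_J(0)=\E\Theta_T[E_\infty]$. By
\eqref{e:ED},
\[ E_\infty=E_j\cap D_{j-1,j+6}\cap D_{j+5,\infty}. \]
We drop the middle event and restore $T_2$. Since $S$ is local, \eqref{e:mix} then applies to all
four arms in the window $A_{j+2,j+3}$. It gives
\[
 \E\Theta_{T\sm T_2}[E_j\cap D_{j+5,\infty}]=\lambda_j\mathcal O,
\]
where $\mathcal O\le\mathcal G$ depends only on the outer sources and the outer environment.

By Lemma~\ref{l:del}(b), deletion of $T_2$ amounts to a factor $\psi\ox\psi$, which depends on
the currents in $A_{j,j+5}$ and on $T\cap A_{j-1,j+6}$. Hence
\[
 0\le\lambda_j\mathcal O-V_J(0)\le
 \E\Theta_T[E_j\cap D_{j-1,j+6}^c]+\E\Theta_{T\sm T_2}[E_j;1-\psi\ox\psi].
\]
On the right-hand side, enlarge $E_j$ to $E_{j-6}$. By Lemma~\ref{l:del}(a), we may then replace
$T$ by $(T\cap B_{j-5})\cup T'$, where $T'=T\cap A_{j-2,j+7}$. We apply \eqref{e:mix} in the
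windows $A_{j-4,j-3}$ and $A_{j+8,j+9}$. This bounds the right-hand side by
$\lambda_{j-6}e_j\mathcal G$, where the number $e_j$ depends on neither the inner nor the outer
data.

We can therefore compute $e_j$ from the test vertex, in the standard environment, with the outer
sources averaged and with no inner event or inner deletion. With $\bar\E$ the corresponding
integral,
\[
 e_j=\bar\E\Theta_{T'}[D^c_{j-1,j+6}]+\bar\E\big(\Theta_{T'\sm T_2}[1]-\Theta_{T'}[1]\big)
 \le2(1-\bar W)\ls d_j .
\]
Here we used $\Theta_{T'}[D_{j-1,j+6}]\ge\Theta_T[E_\infty]$, which follows from
Lemma~\ref{l:del}(a), and then \eqref{e:def}.

The same argument applies to $W_J$, with the same $\mathcal O$. It gives
$W_J=\lambda'\mathcal O+O(d_j)\mathcal G$, with an inner factor that obeys
$\bar W\le\lambda'\le1$. So $\mathcal O=W_J+O(d_j)\mathcal G$, and \eqref{e:cut} follows. For $\Phi$,
the proof is the same with $T=\no$.
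\end{proof}

Set $\delta_j=\lambda_j\bb_j/j$.

\begin{prop}\label{p:apr}
We have $\lambda_j,\kappa_j\ge j^{-C}$ and $d_j\ls\delta_j\ls j^{-2\sigma}$. The ratios
$\lambda_{j+1}/\lambda_j$ and $\kappa_{j+1}/\kappa_j$ are $1+O(\delta_j)$.
\end{prop}

\begin{proof}
Let $R=r_{j+11}$. Take two independent currents, each with its sources integrated over $B(R)$ and
$B(9R)\sm B(8R)$, and normalise them to probability measures. For $w\in B(4R)\sm B(2R)$, let $L(w)$
and $L'(w)$ be the lengths of the edges by which the two backbones leave $w$. Let
$X=\sum_wL(w)L'(w)$. By Lemma~\ref{l:len} and the Cauchy--Schwarz inequality,
$\E X=\sum_w(\E L(w))^2\ge j^{-C}N^{-1}$. By \eqref{e:chain},
$\E L(w)L(w')\le j^CN^{-2}R^{-2}\Gamma(w,w')$, so $\E X^2\le j^CN^{-2}$. Thus the backbones meet with
probability at least $j^{-C}$.

It follows that the integral of $U$ over $B(9R)^4$ is at least $j^{-C}R^{12}$. By \eqref{e:V} and
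\eqref{e:cut}, this integral is $O((\lambda_j+\eta)R^{12})$. By \eqref{e:AG} and the upper bound on
$\Phi$, it is also $O((\kappa_j+\eta)R^{12})$; non-thermal edges have total coupling $O(a^2/N)$ at
a vertex and can be ignored. This proves the lower bounds.

Next, average \eqref{e:cut} with $k=j+1$. The upper bound at scale $j+1$ and the second formula at
scale $j$ give
\[ \lambda_j-\lambda_{j+1}\ls j^{-2\sigma}\lambda_{j-6}. \]
Suppose that $\lambda_{j-6}>2\lambda_j$. Then $\lambda_{j-12}\gtrsim j^{2\sigma}\lambda_{j-6}$. Repeating
this a bounded number of times contradicts $j^{-C}\le\lambda\le C$. So $\lambda_{j-6}\le2\lambda_j$, and
the same argument applies to $\kappa$.

Now \eqref{e:cut} and \eqref{e:def} give $\bar V(0)=\lambda_j(1+o(1))$. We integrate \eqref{e:V} over
four points of $B(2R)$, and keep only $w\in B(R)$. The result is at least $c\lambda_jR^4\chi_R^4$. By
\eqref{e:AD} and the bound on $\gamma$, it is also $O(\bb_j^{-c_0}R^4\chi_R^4)$. Hence
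$\lambda_j\ls\bb_j^{-c_0}$, and $\delta_j\ls j^{-2\sigma}$ as in \eqref{e:d0}.

Finally, \eqref{e:V} and the upper bound in \eqref{e:cut}, at a scale $j-O(1)$, give
$\bar U_{ll'}\ls\ell\delta_j$. So $d_j\ls\delta_j$, and we can repeat the estimate on the ratios with
$\delta_j$ in place of $j^{-2\sigma}$.
\end{proof}

In particular, $\lambda_i=\lambda_j(1+O(\delta_j))$ when $i=j-O(1)$, and negligible errors are small
compared with $\delta_j$, $\lambda_j$ and $\kappa_j$.

\subsection{Flow of the coupling constants}

\begin{theorem}\label{t:flow}
Let $j\le k\le\min\{j+j^\sigma,j_\eps\}$, and let $P=\lambda_j(\bb_k-\bb_j)$. Then
\begin{equation}\label{e:flow}
 \frac{\lambda_k}{\lambda_j}=1-3P+O(\delta_j),\qquad\frac{\kappa_k}{\kappa_j}=1-P+O(\delta_j).
\end{equation}
\end{theorem}

\begin{proof}
Write $\delta=\delta_j$. Then $P\ls\ell\delta$ and $(\ell\delta)^2\ls\delta$. We average
Proposition~\ref{p:cut} at the two scales $j$ and $k$, with the same $R=r_{k+11}$. This gives
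\[
 \lambda_k/\lambda_j=\bar W+O(\delta),\qquad\kappa_k/\kappa_j=1-\bar U_{34}+O(\delta),
\]
where the test points are those of scale $j$.

Let $\E_1$ and $\E_{12}$ be the barred versions of $\mu^1\ox\mu^\no$ and $\mu^1\ox\mu^2$. For a set $T$,
let $q_l(T)=\bar G_l-\bar G_{l,J^*\sm T}$, and let $\bar U_{ll'}(T)$ be $\bar U_{ll'}$ in the
environment $J^*\sm T$. Up to negligible errors, $0\le q_l\le1$, and
\begin{equation}\label{e:W}
 \bar W=\E_{12}\big[(1-q_3(T))(1-q_4(T))-\bar U_{34}(T)\big],\qquad T=S_{<0}.
\end{equation}
Fix $i=j-25$. We call $w$ \emph{exceptional} if it is within distance $r_{i+11}$ of a source or of a
previously deleted cluster. By the short line rule, and by Lemma~\ref{l:cross} applied around $w$,
exceptional points contribute negligibly to the means below.

\emph{Step 1: the tree term.} We show that
\begin{equation}\label{e:s1}
 \bar U_{ll'},\quad\E_1\bar U_{23}(S),\quad\E_{12}\bar U_{34}(S_{<0})
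 \quad\text{all equal }P+O(\delta).
\end{equation}
By monotonicity of $U$, the upper bounds follow from the standard case. There \eqref{e:V} and
\eqref{e:cut} give
\[
 \bar U_{ll'}\le\lambda_i\int_wG(u_l,w)G(u_{l'},w)\gamma(w)^2+\eta=P+O(\delta).
\]
For the lower bounds, we may delete all of $S$. We apply \eqref{e:cut} and \eqref{e:def} at scale $i$
around each non-exceptional $w$. This bounds $V_J(w)$ from below by $\lambda_i$ times the product of
the four $G_J$-lines at $w$, with two kinds of error. One is a relative error $O(\delta)$. The other
consists of terms in which two of the lines are replaced by $U$.

Replacement of a $G_J$-line by a $G$-line costs the mean of $G-G_{J^*\sm S}$. By \eqref{e:H} and
\eqref{e:three}, this mean is also bounded by terms containing $U$. In each case we bound $U$ by the
tree diagram, using \eqref{e:V} and \eqref{e:cut}. We obtain diagrams with two internal vertices and
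a factor $O(\lambda_j^2)$. These are $O((\ell\delta)^2)$, and \eqref{e:s1} follows. This proves the flow
of $\kappa$.

\emph{Step 2: a second moment.} Let $T_0$ be empty, or let it be the cluster of arm $1$ under $\E_1$.
Let $S$ be the cluster of another arm $l$, with a sourceless partner, in $J^*\sm T_0$. For a further
arm $l'$, let $\Delta=q_{l'}(T_0\cup S)-q_{l'}(T_0)$. We show that
\begin{equation}\label{e:s2}
 \E\Delta^2\ls(\ell\delta)^2\ls\delta .
\end{equation}
Let $\phi(w)=G(u_{l'},w)\gamma(w)$ and $\alpha^w=\alpha_i^w(S_{<w})$. By \eqref{e:tel} and
\eqref{e:hup}, $\Delta\le\int_w\phi\,\one_w\alpha^w$, up to an error with negligible mean.

Define $\Delta^w$ like $\Delta$, but with the box $w+B_{i+4}$ also deleted. For non-exceptional $w$,
we have $\Delta\le\Delta^w\le\Delta+\eta$, since the backbone of arm $l'$ meets this box with negligible
weight. Moreover, $\Delta^w$ depends only on $m$ outside $w+B_{i+3}$. So \eqref{e:sw} and \eqref{e:mix}
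allow us to replace $\alpha^w$ by $\lambda_i$ in $\E[\one_w\alpha^w\Delta^w]$. With $X=\int_w\phi\,\one_w$,
this gives
\[ \E\Delta^2\le\lambda_i\E[X\Delta]+\eta . \]
By \eqref{e:2pt}, $\E X^2\ls(\ell\bb_j/j)^2$. The Cauchy--Schwarz inequality now proves \eqref{e:s2}.

\emph{Step 3: half-spaces.} We show that, for $l=3,4$,
\begin{equation}\label{e:s3}
 \E_{12}\,q_l(S_{<0})\le P+O(\delta),\qquad\E_{12}[q_l(S)-q_l(S_{<0})]\le P+O(\delta).
\end{equation}
These are the contributions of $w<0$ and $w\ge0$ to \eqref{e:tel}. By \eqref{e:hup}, each is bounded
by $\E_{12}\int\phi\,\one_w\alpha^w$ over the half-space, with $\phi=G(u_l,\cdot)\gamma$. By \eqref{e:1pt},
the regions $w\in B_{j-8}$ and $|w|>Rj^C$ contribute $O(\delta)$ if $C$ is large. We divide the rest into
$j^{O(1)}$ dyadic pieces $Q$.

For each piece, $\int_Q\phi\,\one_w$ has second moment $j^{O(1)}$. Indeed, $S$ consists of at most two
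clusters, and by switching,
\[
 \mu^{A_1}\ox\mu^{A_2}[a^41_{w\leftrightarrow w'}]
 \le\pair{\sigma_w\sigma_{w'}\sigma_{A_1}}\pair{\sigma_w\sigma_{w'}\sigma_{A_2}};
\]
the Gaussian inequality then applies. So we may truncate $\int_Q\phi\,\one_w\alpha^w$ at a large power of
$j$, and apply \eqref{e:mix} in the window $A_{j-10,j-9}$ to move both $u_1$ and $u_2$ to $0$. Let $\E_0$
be the resulting measure. By \eqref{e:sw} and translation by $-w$,
\begin{align*}
 \chi_R^2\,\E_0\int_Q\phi\,\one_w\alpha^w
 &=\int_{t,z\in B(R)}\int_{w\in Q}\phi(w)\,\mu^{tz}\ox\mu^\no[\one_0\one_w\alpha^w]\\
 &=\int_{t,z}\mu^{0t}\ox\mu^{0z}\Big[\alpha^0\int_{w\in Q}\phi(w)\,
 1_{\{t+w,\,z+w\in B(R)\}}\,\one_{-w}\Big].
\end{align*}
The last inner integral depends only on $m$ outside $B_{j-9}$, and it obeys the same second moment
bound. So \eqref{e:mix} replaces $\alpha^0$ by $\lambda_i$. We undo the translation, and use
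$\E_0\one_w\le2G(0,w)\gamma(w)+\eta\Gamma(w)$, which follows from \eqref{e:1pt}. The total is at most
$2\lambda_i\int G(0,w)G(u_l,w)\gamma(w)^2+O(\delta)$, integrated over the half-space. By the symmetry
$w\mapsto-w$, this is $P+O(\delta)$.

\emph{Step 4: conclusion.} By \eqref{e:three}, \eqref{e:H}, and Steps 1 and 2,
\[
 \E_{12}[q_3(S);\mathcal D]=\E_1\big[q_3(S)-q_2(S)q_3(S)+\bar U_{23}(S)\big]+\eta=2P+O(\delta),
\]
where we used $\E_1q_3(S)=\bar U_{13}$. This matches the sum of the two upper bounds in \eqref{e:s3}.
Hence
\[
 \E_{12}\,q_3(S_{<0})=P+O(\delta),\qquad\E_{12}[q_3(S);\mathcal D^c]=O(\delta).
\]
On $\mathcal D$, write $q_3(S)=q_3(S_1)+\Delta$ and apply \eqref{e:s2} to both terms. This gives
$\E_{12}\,q_3(S)^2=O(\delta)$. The same statements hold for $q_4$. With \eqref{e:s1}, we conclude from
\eqref{e:W} that $\bar W=1-3P+O(\delta)$.
\end{proof}

\begin{prop}\label{p:sol}
There exists $\kappa_*>0$ such that, as $j\to\infty$, uniformly in $\eps$ with $j\le j_\eps$,
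\[ \lambda_j\sim\frac1{3\bb_j},\qquad\kappa_j\sim\kappa_*\bb_j^{-1/3}. \]
In particular, $\delta_j\ls1/j$.
\end{prop}

\begin{proof}
Since $P^2\ls\delta_j$, \eqref{e:flow} gives
\[
 \lambda_k^{-1}-\lambda_j^{-1}=3(\bb_k-\bb_j)+O(\bb_j/j),\qquad
 \log\frac{\kappa_k^3}{\lambda_k}-\log\frac{\kappa_j^3}{\lambda_j}=O(\delta_j).
\]
We iterate with steps of size $\lfloor j^\sigma\rfloor$, from a fixed large scale. The errors in the first
equation sum to $O(\sum_{i\le j}\bb_ii^{-1-\sigma})$. This is $o(\bb_j)$, because $\bb_j\uparrow\infty$. The
initial value is bounded uniformly in $\eps$, by Proposition~\ref{p:apr}. This proves the formula for
$\lambda_j$.

The errors in the second equation are then summable. So, for $j\ge j_1$,
$\kappa_j^3\bb_j=\kappa_{j_1}^3\bb_{j_1}(1+o(1))$, where $o(1)\to0$ uniformly as $j_1\to\infty$. By
Proposition~\ref{p:cut}, $\kappa_{j_1}=\bar\Phi(1+O(1/j_1))$, with the average taken at scale $j_1$. For fixed
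$j_1$, $\bar\Phi$ is a finite combination of spin correlations. It therefore converges as $N\to\infty$ and
$\eps\downarrow0$. Hence $\kappa_j^3\bb_j$ has a positive limit.
\end{proof}

\section{Proof of main results}\label{s:pf}

\subsection{Derivative of the two-point function}

Let $j=j_\eps$. The Fourier transform of $G$ is denoted $\hat G$. By \eqref{e:DP} and \eqref{e:close},
$\eps^{-1}j^{-C}\le\chi\le\eps^{-1}j^C$. In sums over outer sources, the box $B_{j+10}$ and the exterior of
$B(\eps^{-1/2}j^C)$ therefore contribute negligibly, for large $C$. The diagram rules apply with $\ell=1$ and
with $\chi$ in place of $\chi_R$.

\begin{prop}\label{p:der}
There is $\tilde\kappa=\kappa_j(1+O(1/j))$, independent of $p$, such that
\begin{equation}\label{e:der}
 -\partial_\eps\hat G(p)=\tilde\kappa\,\hat G(p)^2+\mathcal E(p),
\end{equation}
with $|\mathcal E(0)|\ls\kappa_jj^{-2}\chi^2$ and
$|\mathcal E(p)-\mathcal E(0)|\ls\kappa_jj^{-2}\chi^2\xi^2|p|^2$.
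\end{prop}

\begin{proof}
By \eqref{e:Phi}, the left-hand side is $\int_{x,y}\Phi(x,y)\cos(p\cdot(x-y))$. Let
$F=D_{j+1,j+5}\sm D_{j+4,\infty}$. By \eqref{e:ED},
\[ 1_{E_\infty}=1_{E_{j+5}}-1_{E_j\cap F}+1_{(E_j\sm E_{j+2})\cap F}. \]
Write $U=U(u_3,x;u_4,y)$, and let $\Theta$ be the measure of two arms from $0$ to $x$ and $y$. By \eqref{e:mix},
$\Theta[F]\le\Theta[D^c_{j+4,\infty}]\le U$. We apply \eqref{e:mix} to each of the three terms, and use
$\kappa_j-\kappa_{j+2}\ls\kappa_j/j$. Up to negligible errors,
\[ \Phi(x,y)=\kappa_{j+5}G(x)G(y)-\kappa_j\Theta[F]+O(\kappa_jU/j). \]
The same formula holds for $H(u_3,x;u_4,y)=G(x)G(y)-U$, with inner factors $1-O(1/j)$ in place of $\kappa$. We
eliminate $\Theta[F]$ between the two formulas, and obtain
\begin{equation}\label{e:Phi2}
 \Phi(x,y)=\kappa'G(x)G(y)-\kappa_jU(1+O(1/j)),
\end{equation}
with $\kappa'=\kappa_j(1+O(1/j))$ independent of $x,y$.

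As in Step 1 of the proof of Theorem~\ref{t:flow},
\[ U=\lambda_j\int_wG(u_3,w)G(u_4,w)G(w,x)G(w,y)+\text{errors}. \]
The errors are $O(1/j)$ times the main term, and $O(\lambda_j^2)$ times diagrams with two internal vertices. The
main term contributes exactly $\lambda_j(G*G)(u_3-u_4)\hat G(p)^2$, and the coefficient is $O(1/j)$. We absorb
it into $\tilde\kappa$.

The errors integrate over $x,y$ to $O(j^{-2}\chi^2)$. It remains to show that the extra weight $|x-y|^2$ costs
$O(\xi^2)$. This is clear when the weight falls on an outer leg. Otherwise it falls on the two lines between the
internal vertices. Let $z^2=\bb_j/j^{1+\theta}$. By \eqref{e:z}, this weighted bubble is $O(z\chi)$. By Chebyshev's
inequality and \eqref{e:z}, $\chi\le2\chi_{2\xi}\ls z\xi^2$; here $\xi\ge r_j$ because $\xi^2\gtrsim\chi$. So the
weighted bubble is $O(\xi^2\bb_j/j)$, as required.
\end{proof}

In particular, by Proposition~\ref{p:sol},
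\begin{equation}\label{e:ode}
 \partial_\eps\chi^{-1}\sim\kappa_*\,\bb(\eps^{-1/2})^{-1/3}.
\end{equation}
We now let $N\to\infty$.

\subsection{Proof of Theorem~\ref{t:G}: two-point function}

Let $Y_\eps(p)=|p|^{-2}(\hat G(p)^{-1}-\chi^{-1})$, so that $Y_\eps(0)=\xi^2/8\chi$. We have
$0\le\chi-\hat G(p)\ls\chi\xi^2|p|^2$. So \eqref{e:der} gives, as long as $\hat G(p)>0$,
\begin{equation}\label{e:Y}
 |\partial_\eps Y_\eps(p)|\ls j_\eps^{-2}\,Y_\eps(0)\,\big(1+\chi|p|^2Y_\eps(p)\big)^2\,
 |\partial_\eps\log\chi| .
\end{equation}
Since $j_\eps^{-2}\asymp(\log\chi)^{-2/(1+\theta)}$ and $\theta<1$, this factor is integrable against $d\log\chi$.
The case $p=0$ shows that $Y_\eps(0)$ has a limit $1/Z\in(0,\infty)$. This proves that $\xi^2\sim8\chi/Z$.

Next, let $p=k/\sqrt{\chi(\eps)}$, with $k\in\mathbb R^4$ fixed. For fixed $\eps_0$, we have
$Y_{\eps_0}(p)\to Y_{\eps_0}(0)$ as $\eps\downarrow0$. By \eqref{e:Y} and continuity, the variation of $Y(p)$ on
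$[\eps,\eps_0]$ is arbitrarily small when $\eps_0$ is small. Thus $Y_\eps(p)\to1/Z$, and
$\hat G(p)/\chi\to Z/(|k|^2+Z)$. This gives weak convergence of $\chi G_\eps(\sqrt\chi\,\cdot)$. The gradient bound
makes the convergence locally uniform away from $0$.

For the critical two-point function, let $x=\sqrt{\chi(\eps)}\,y$, with $|y|$ small and fixed. For $\eps'\le\eps$,
we use \eqref{e:Phi} and the upper bound on $\Phi$ at scale $j=j_\eps$. Since $G\ls\Gamma$, we have
$(G_{\eps'}*G_{\eps'})(x)\ls\log(\chi(\eps')/|x|^2)$. Therefore
\[
 -\partial_{\eps'}G_{\eps'}(x)\ls\bb_j^{-1/3}\log\frac{\chi(\eps')}{|x|^2}+\eta\log\frac1{\eps'} .
\]
By \eqref{e:z} and \eqref{e:ode}, $\chi(\eps)^{-1}\asymp\eps\bb_j^{-1/3}$ and
$\chi(\eps')\ls\chi(\eps)(\eps/\eps')^2$. Integration over $\eps'\in(0,\eps)$ gives
\[ 0\le|x|^2\big(G_0(x)-G_\eps(x)\big)\ls|y|^2\log|y|^{-1}. \]
Let $|x|\to\infty$, choosing $\eps$ so that $|y|$ stays fixed, and then let $|y|\to0$. Since
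$(-\Delta_{\mathbb R^4}+Z)^{-1}(0,y)\sim1/4\pi^2|y|^2$ as $y\to0$, this proves that
$|x|^2G_0(x)\to Z/4\pi^2$. \qed

\subsection{Proof of Theorem~\ref{t:chi}: susceptibility}

Theorem~\ref{t:G} gives $\bb(r)\sim(Z^2/8\pi^2)\log r$. Hence
\begin{equation}\label{e:b}
 \bb_{j_\eps}\sim\bb(\eps^{-1/2})\sim\frac{Z^2}{16\pi^2}\log\eps^{-1}.
\end{equation}
We integrate \eqref{e:ode} from $\eps=0$, where $\chi^{-1}$ vanishes. This proves the theorem, with
$A=\kappa_*^{-1}(Z^2/16\pi^2)^{1/3}$. \qed

\subsection{Proof of Theorem~\ref{t:cH}: specific heat and coupling constant}

By \eqref{e:V} and translation invariance, $\sum_{x,y,z}|u_4(0,x,y,z)|$ is twice the integral of $V(0)$ over its
four outer sources. By \eqref{e:cut} and \eqref{e:def}, this is $2\lambda_{j_\eps}\chi^4(1+o(1))$. Hence
$g_R\sim2Z^2\lambda_{j_\eps}$. The formula for $g_R$ follows from Proposition~\ref{p:sol} and \eqref{e:b}.

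By \eqref{e:en}, $c_H$ is the limit as $N\to\infty$ of
\[ \frac12\int_x\frac1{N^2}\sum_{v,v'}H(0,x;v,v'), \]
where $v$ and $v'$ are thermal neighbours of $0$ and $x$. Let $x\in A_{j+12,j+13}$ with $j\le j_\eps$. We apply
Proposition~\ref{p:cut} around $0$, and then around $x$. The integrand becomes
\[ \kappa_j^2H(u_3,x+u_3;u_4,x+u_4)+O(\kappa_j/j)\Gamma(x)^2 . \]
By the tree bound, this $H$ equals $G_0(x)^2(1+O(1/j))$. Also, $\kappa_j\asymp j^{-(1+\theta)/3}\gg1/j$. So the
integrand is asymptotic to $\kappa_j^2G_0(x)^2$. By the same argument at scale $j_\eps$, and by \eqref{e:DP}, all
larger $x$ contribute $O(\kappa_{j_\eps}^2j_\eps^\theta)$ in total, which is of lower order. Therefore
\[
 c_H\sim\frac{\kappa_*^2}2\sum_{j\le j_\eps}\bb_j^{-2/3}(\bb_{j+1}-\bb_j)
 \sim\frac32\kappa_*^2\,\bb_{j_\eps}^{1/3}.
\]
With \eqref{e:b} and the value of $A$, this is the stated formula. \qed

\appendix
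\section{Bound on the decay length}\label{s:app}

We prove the last bound in \eqref{e:DP}. For a finite set $D\ni0$, let
\[ \phi(D)=\beta\sum_{x\in D,\ y\notin D,\ x\sim y}\pair{\varphi_0\varphi_x}_D, \]
where $\beta$ is the nearest-neighbour coupling. By the Simon--Lieb inequality and the infrared bound, it suffices
to find $D$ of diameter at most $\eps^{-1/2}(\log\eps^{-1})^C$ with $\phi(D)\le3/4$; see \cite[Section 1.1]{DP}. This
is the finite-size criterion used in Section~\ref{s:el}.

Fix the single-spin measure, and let $\beta=\beta_c-s$. Let $L$ be the smallest scale at which some $D$ has
$\phi(D)<1/2$. By \cite{DP}, the two-point function is at least $c/(|x|^2\log|x|)$ for $2\le|x|\le L$. By \cite{AG},
$\chi\ls s^{-1}\log s^{-1}$. Hence $L\ls s^{-1/2}\log s^{-1}$. This settles the Ising case.

For $\varphi^4$, take the single-spin potential $\frac14gt^4+\frac12(\nu_c+8)t^2$. Its critical coupling is $\beta_c=1$.
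Indeed, if $\beta_c>1$, then by sharpness \cite{ABF} the finite-size criterion holds at $\beta=1$. It then also holds
for some $\nu<\nu_c$, which is impossible. If $\beta_c<1$, the free state at $\beta=1$ has long-range order
\cite{ABF,GPPS}. This contradicts $G_0=\sup_{\eps>0}G_\eps\ls\Gamma$.

Let $T=\log\eps^{-1}$ and $s=c\eps/T^2$, and choose $D$ as above for $\beta=1-s$. Rescale that model to have
nearest-neighbour coupling $1$. This leaves $\phi(D)$ unchanged, and changes the potential by $O(s)t^4+O(s)t^2$. For
small $c$, the potential at $\nu_c+\eps$ minus this rescaled potential is increasing on $[0,T]$.

Now restrict all spins in $D$ to $[-T,T]$. By Griffiths' inequality, the correlations at $\nu_c+\eps$ are then the
smaller ones. By the Gaussian inequality, the spins of both models have uniformly sub-Gaussian tails. So the restriction
changes $\phi(D)$ by at most $|D|^Ce^{-cT^2}=o(1)$. Hence $\phi(D)\le3/4$ at $\nu_c+\eps$, for small $\eps$. \qed

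\end{document}
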